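\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Theorem}{Main Result}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\proof}{\emph{Proof.~}}
\def\qed{{\hfill\nobreak$\Box$}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\begin{document}

\title{\bf Affine $\R$-buildings and symmetric spaces recognized at infinity, without local compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the geodesically complete Hadamard spaces whose Tits boundary is a thick irreducible spherical building of rank $r\geq2$. Such a space is an affine $\R$-building if it has branching geodesics. Otherwise it is, up to scale, a Riemannian symmetric space of non-compact type, or an infinite-dimensional symmetric space of type $\mathrm{O}(r,\infty)$, $\mathrm{U}(r,\infty)$ or $\mathrm{Sp}(r,\infty)$. The locally compact case is a theorem of Leeb. We assume no local compactness, no bound on the dimension and no group action. As an application, a generalized polygon at infinity of a geodesically complete Hadamard space either inherits a valuation from an $\R$-building or belongs to an explicit list of real Moufang polygons.
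\end{abstract}

\section{Introduction}

Tits \cite{Tits86} classified the affine buildings of dimension at least three, discrete or not, by passing to their spherical buildings at infinity. In dimension two there is no classification. For instance, Berenstein and Kapovich \cite{BK} constructed $\R$-buildings with a generalized $n$-gon at infinity for every $n$. One can still ask how to recognize an $\R$-building from what it leaves at infinity. Struyve and Van Maldeghem \cite{SV1,SV2} approached this question through valuations. They showed that the polygon at infinity of a two-dimensional $\R$-building carries a valuation. They also recovered the building from the valuation for $n=3,4$, and for $n=6$ in the discrete case. For projective planes their axioms say that distances are ultrametric and that the sine rule holds.

The real elliptic plane has a sine rule too, and it lies at infinity of a symmetric space. This suggests a dichotomy like the one in Ostrowski's theorem on absolute values. Suppose that a spherical building is the boundary of a space of non-positive curvature in which geodesics extend. Is the ultrametric behaviour then automatic, apart from the classical archimedean examples?

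For locally compact spaces the answer is a theorem of Leeb \cite{Leeb}: the space is a Euclidean building or a Riemannian symmetric space. This extends work of Ballmann, Burns--Spatzier, Eberlein and Gromov on manifolds (see \cite{BGS,BS}). It underlies later rigidity theorems such as those of Caprace--Monod \cite{CM} and Stadler \cite{Sta}; see also the survey \cite{Kra}. But a locally compact $\R$-building is a cell complex. So Leeb's theorem does not reach the non-discrete buildings, nor the simplicial ones with infinite residues. It also misses the infinite-dimensional symmetric spaces of finite rank, proposed for study by Gromov \cite{Gro} and investigated by Duchesne \cite{Duc}.

Here we answer the question for arbitrary Hadamard spaces and in every rank $r\geq2$. The spaces just named are the only ones that must be added to Leeb's list. Our starting point is a space rather than a valuation, so the result complements the reconstruction problem of \cite{SV2} and does not depend on it.

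Several ideas come from earlier work. We take from \cite{Leeb} the division according to whether geodesics branch, the construction of flats from regular lines, and the comparison of cross-sections of parallel sets. The boundary involutions $\iota_x$ are used in \cite{Leeb}, following Gromov \cite{BGS}. Lemma~\ref{flats}(a) is a form of Kostant's convexity inequality. Lemmas~\ref{finsler} and~\ref{core} are modelled on convexity properties known for symmetric spaces and buildings (cf.\ \cite{KLP}).

Leeb uses local compactness to fill apartments at infinity with flats, to identify cross-sections as trees, and to produce a Lie group by the Gleason--Yamabe theorem. All three steps need other arguments. In the branching case we show that branching along one wall forces the cross-section along a neighbouring wall to be a tree. This argument also works in an ultrapower, where it supplies the uniform estimates needed in the non-branching case. There we prove that geodesic symmetries are isometries, obtain root elations as limits, and only then fill all apartments with flats. The classification of Moufang buildings and Ostrowski's theorem finish the proof.

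\section{Preliminaries and Main Results}

\subsection{Hadamard spaces}

A \emph{Hadamard space} $(X,\dd)$ is a complete CAT(0) space. It is \emph{geodesically complete} if every non-trivial segment lies in a line. Such a space \emph{branches} if two distinct lines share a ray; otherwise segments extend uniquely. The \emph{Tits boundary} $\partial X$ carries the metric $\angle(\xi,\eta)=\sup_x\angle_x(\xi,\eta)$. We write $b_\xi$ for a Busemann function of $\xi$, decreasing towards $\xi$. The following standard facts need no local compactness; see \cite[II.2, II.3, II.8, II.9]{BH} and \cite[\S2]{KL}.

\begin{itemize}
\item[(H1)] The Tits boundary and the completed spaces of directions are CAT(1). Comparison angles at $x$ between points on the rays to $\xi$ and $\eta$ lie between $\angle_x(\xi,\eta)$ and $\angle(\xi,\eta)$, and tend to the latter at infinity. If $\angle_x(\xi,\eta)=\angle(\xi,\eta)<\pi$, the rays bound a flat sector.
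\item[(H2)] The function $b_\xi$ is convex and $1$-Lipschitz. Along the ray from $x$ to $\eta$ its slope starts at $-\cos\angle_x(\xi,\eta)$ and tends to $-\cos\angle(\xi,\eta)$.
\item[(H3)] The union of the flats parallel to a flat $M$ is a closed convex product $M\times Z$, its \emph{parallel set}. The parallel set of a line with ends $\xi,\xi'$ is the minimum set of $b_\xi+b_{\xi'}$. If $\angle(\xi,\eta)+\angle(\eta,\xi')=\pi$, it contains the rays from its points to $\eta$.
\item[(H4)] Two closed convex geodesically complete subsets $P,P'$ at finite Hausdorff distance are \emph{parallel}: they are the ends of a convex product $P\times[0,\delta]$.
\end{itemize}

Ultralimits are taken along a fixed non-principal ultrafilter on $\mathbb{N}$. An ultralimit of pointed Hadamard spaces is a Hadamard space.

\subsection{Spherical buildings}

Let $W$ be a finite irreducible reflection group on a Euclidean space $V$ of dimension $r\geq2$, with closed fundamental sector $V^+$. A \emph{root} is a unit vector $\alpha$ normal to a reflection hyperplane, and we write $\alpha(v)=\<\alpha,v\>$. Put
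\[ [u,v]=\max_{w\in W}\<wu,v\>. \]
This equals $\<u,v\>$ when $u$ and $v$ lie in a common sector.

Throughout, $\Delta$ is a thick spherical building of type $W$, with its CAT(1) metric $\dd_\Delta$. For $r=2$ it is a generalized $n$-gon with $n\geq3$. Let $C\Delta$ be the Euclidean cone over $\Delta$. Each of its vectors has a \emph{type}, which is a vector of $V$ defined up to $W$. Antipodal points have opposite types. For a chamber $c$ and $v\in V^+$, we write $c(v)$ for the vector of type $v$ over $c$. The cone $CA$ over an apartment is always identified with $V$ so as to preserve types. If a panel $\sigma$ lies in a wall $m$, then each chamber $c\supset\sigma$ lies in a unique half-apartment $h_c$ bounded by $m$, and $h_c\cup h_d$ is an apartment for $c\neq d$. Any two apartments are joined by a chain of apartments in which consecutive members share a half-apartment.

A subset of $\Delta$ is \emph{convex} if it contains the geodesic between any two of its points at distance less than $\pi$. The next lemma is a version of Tits' rigidity theorem \cite[4.1.1]{Tits74}.

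\begin{lemma}\label{rigid}
A convex subset $D$ that contains an apartment $A$ and all neighbours of some chamber of $A$ equals $\Delta$. In particular, an automorphism fixing these chambers pointwise is trivial.
\end{lemma}
\proof
Call a chamber \emph{full} if it lies in $D$ together with its neighbours. Let $e$ be full and let $e'\subset D$ be opposite $e$. By convexity their apartment lies in $D$. A neighbour of $e'$ lies in a half-apartment that is bounded by a wall of this apartment and contains $e$ or a neighbour of $e$. That half-apartment is covered by geodesics from an interior point of the latter chamber to the wall. So $e'$ is full. If $e_1$ is a neighbour of $e$, thickness gives a chamber equal or adjacent to $e'$ that is opposite both $e$ and $e_1$. This chamber is full, and hence so is $e_1$. Now continue along galleries. \qed

A \emph{root elation} of a half-apartment $h$ is a type-preserving automorphism fixing every chamber that has a panel in $h$ but not in its boundary. Root elations form the \emph{root group} $U_h$. By irreducibility every root is conjugate to a positive non-simple root. So $h$ contains a chamber with no panel in its boundary, and $U_h$ acts freely on the apartments containing $h$ by Lemma~\ref{rigid}. The building is \emph{Moufang} if all these actions are transitive.

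\subsection{$\R$-buildings and symmetric spaces}

We use the axioms of Kleiner and Leeb \cite[4.1.2]{KL}. Suppose that each oriented segment of a Hadamard space has been given a type. Suppose also that we have a family of type-preserving isometric embeddings of $V$, called \emph{charts}, that is closed under precomposition with $W\ltimes V$. The axioms are as follows.
\begin{itemize}
\item[(EB1)] The angle between the types, taken in $V^+$, of two segments with a common origin is at most their comparison angle.
\item[(EB2)] The angle between two such segments is one of the finitely many angles between vectors of $V$ of these types.
\item[(EB3)] Every segment, ray and line lies in the image of a chart.
\item[(EB4)] Transition maps between charts are restrictions of elements of $W\ltimes V$.
\end{itemize}
By Parreau \cite{Par}, these spaces are exactly the metrically complete $\R$-buildings in the sense of Tits, with their maximal systems of apartments.

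Let $H$ be an infinite-dimensional inner product space over $\K\in\{\R,\C,\HH\}$. Give $E=\K^r\oplus H$ the hermitian form $|a|^2-|b|^2$, and let $X_r(H)$ be the set of positive definite $r$-dimensional subspaces of $E$. It is a directed union of finite-dimensional symmetric spaces, and it is complete exactly when $H$ is a Hilbert space. In that case it is a geodesically complete Hadamard space, and its Tits boundary is the building of totally isotropic subspaces of $E$. See \cite{Duc} for separable $H$; the general case follows because every countable configuration involves only a separable subspace.

\subsection{Main Results}

Let $X$ be a geodesically complete Hadamard space whose Tits boundary is a thick irreducible spherical building $\Delta$ of rank $r\geq2$.

\begin{Theorem}
If $X$ branches, then $X$ is an $\R$-building with building at infinity $\Delta$.
\end{Theorem}

\begin{Theorem}
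If $X$ does not branch, then its geodesic symmetries are isometries, every apartment of $\Delta$ bounds a unique flat, $\Delta$ is Moufang, and every root elation is induced by a unique isometry of $X$.
\end{Theorem}

\begin{Theorem}
If $X$ does not branch, then after rescaling it is isometric to an irreducible finite-dimensional Riemannian symmetric space of non-compact type, or to $X_r(H)$ for an infinite-dimensional Hilbert space $H$ over $\R$, $\C$ or $\HH$.
\end{Theorem}

\subsection{Two applications}

The first application is the dichotomy for polygons. Valuations are meant in the sense of \cite{SV1,SV2}. A valuation is \emph{trivial} if it vanishes on all pairs of distinct elements.

\begin{theorem}\label{polygons}
Let the generalized $n$-gon $\Gamma$, $n\geq3$, be the Tits boundary of a geodesically complete Hadamard space $X$. Then one of the following holds.
\begin{itemize}
\item[\rm(i)] The space $X$ is a two-dimensional $\R$-building. For $o\in X$ and collinear points or concurrent lines $a,b$, let $u_o(a,b)$ be the length of the common part of the rays from $o$ to $a$ and $b$. Then $u_o$ is a valuation on $\Gamma$ with weights $|\sin(i\pi/n)|$. If it is trivial, then $X$ is the cone over $\Gamma$.
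\item[\rm(ii)] The space $X$ is symmetric, $n\in\{3,4,6\}$, and $\Gamma$ is the Moufang polygon of a simple Lie group of real rank two or the quadrangle at infinity of some $X_2(H)$.
\end{itemize}
\end{theorem}

The second application removes thickness and irreducibility.

\begin{theorem}\label{products}
A geodesically complete Hadamard space whose Tits boundary is a spherical building is a finite product of spaces of the following kinds: Euclidean spaces, spaces with discrete Tits boundary, $\R$-buildings, and the symmetric spaces of the third main result.
\end{theorem}

\section{Proof of the first main result}

We work in a larger class of spaces, which is closed under ultrapowers. A \emph{$\Delta$-space} is a Hadamard space $X$ with a $1$-Lipschitz map $\Delta\to\partial X$ such that every oriented segment extends to a ray ending in the image. The map need not be injective. We use the same letter for a point of $\Delta$ and its image, so that $\angle_x\leq\angle\leq\dd_\Delta$. Until Subsection~\ref{axioms}, $X$ is any $\Delta$-space.

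\subsection{Flats}

For $x\in X$ and $\eta\in C\Delta$, let $x+\eta$ be the point at distance $|\eta|$ on the ray from $x$ in the direction $\eta$. Every point of $X$ has this form. Put $\<\xi,\eta\>_x=|\xi||\eta|\cos\angle_x(\xi,\eta)$. Points $\xi,\xi'\in\Delta$ are \emph{$x$-opposite} if $\angle_x(\xi,\xi')=\pi$; they are then antipodal in $\Delta$. Extending the segment from $x+\xi$ to $x$ shows that every $\xi$ has an $x$-opposite point.

An apartment $A$ is \emph{flat at $x$} if $\eta\mapsto x+\eta$ is an isometric embedding of $CA=V$. We call this embedding a \emph{chart}. The apartment is then flat at every point of the image, with the same image.

\begin{lemma}\label{flats}
Let $x\in X$.
\begin{itemize}
\item[\rm(a)] If $\xi,\eta$ have types $u,v$, then $\<\xi,\eta\>_x\leq[u,v]$. Hence $\angle_x=\dd_\Delta$ on each chamber.
\item[\rm(b)] Any two $x$-opposite points lie in an apartment that is flat at $x$. So does any chamber.
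\item[\rm(c)] Let $x+c(v)=x+d(v)$ with $v$ interior to $V^+$, and let $A\supset c$ be flat at $x$. Then some apartment containing $d$ is flat at $x$ and has the same chart near $0$. In particular $x+c(u)=x+d(u)$ for all small $u\in V^+$.
\end{itemize}
\end{lemma}
\proof
(a) Take unit vectors. Let $\xi'$ be $x$-opposite $\xi$, and let $\xi''$ be the antipode of $\xi'$ in an apartment containing $\xi'$ and $\eta$. Then $\xi''$ has type $u$, and
\[ \angle_x(\xi,\eta)\geq\pi-\angle_x(\xi',\eta)\geq\pi-\dd_\Delta(\xi',\eta)=\dd_\Delta(\xi'',\eta). \]

(b) Suppose that $A$ contains $x$-opposite points $\xi,\xi'$, and that $\angle_x=\dd_\Delta$ on a neighbourhood of $\xi$ in $A$. We claim that $A$ is flat at $x$. Every $\eta\in A$ satisfies $\dd_\Delta(\xi,\eta)+\dd_\Delta(\eta,\xi')=\pi$. So these two distances agree with the corresponding values of $\angle_x$ and $\angle$. By (H3), the rays from $x$ to the points of a meridian from $\xi$ to $\xi'$ fill a half-plane $\R\times\rho$ in the parallel set $\R\times Z$. Take two meridians. For large $t$, the directions of the points $(t,\rho(s))$ and $(t,\rho'(s'))$ are near $\xi$. By (H1) their distance is the same as in $CA$. Since this distance does not depend on $t$, the claim follows.

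By (a) the claim applies when $\xi$ is interior to a chamber. Thus every chamber lies in an apartment flat at $x$. For arbitrary $\xi$, choose $A_0\ni\xi$ flat at $x$. The geodesics from $\xi$ to $\xi'$ that start in $A_0$ form an apartment, and the claim applies to it.

(c) The chamber $c'$ of $A$ opposite $c$ has an interior point that is $x$-opposite a point of $d$. By (b), the apartment spanned by $c'$ and $d$ is flat at $x$. The two charts agree on $-V^+$ and at $v$. Hence they agree on the closed convex hull, which contains the neighbourhood $v-V^+$ of $0$. \qed

For a unit vector $v\in V$ put
\[ N_v(x,z)=\sup\{b_\zeta(z)-b_\zeta(x):\zeta\in\Delta\mbox{ has type }-v\}. \]

\begin{lemma}\label{finsler}
The function $N_v(x,\cdot)$ is convex and $1$-Lipschitz. If $\eta$ has type $u$, then $N_v(x,x+\eta)=[u,v]$. Moreover $N_v(x,z)=N_{-v}(z,x)$.
\end{lemma}
\proof
The first assertion follows from (H2), which also gives
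\[ b_\zeta(x+\eta)-b_\zeta(x)\leq-|\eta|\cos\dd_\Delta(\zeta,\eta/|\eta|)\leq[u,v]. \]
Equality holds for a suitable $\zeta$ in an apartment that contains the direction of $\eta$ and is flat at $x$. The last assertion can be read off in the chart of this apartment. \qed

By Lemma~\ref{flats}(a), the type of $\eta$ depends only on the segment from $x$ to $x+\eta$. We call it the type of the segment.

\subsection{Cores of parallel sets}

Let $m$ be a wall of $\Delta$ and $\sigma\subset m$ a panel. Suppose that $\eta\mapsto x+\eta$ is isometric on $Cm$, with image $M$. Write the parallel set of $M$ as $M\times Z$, with $x=(0,y)$. For a chamber $c\supset\sigma$, each point of $h_c$ lies on a geodesic between any two antipodal points of $m$. As in the proof of Lemma~\ref{flats}(b), it follows that $\eta\mapsto x+\eta$ maps $Ch_c$ isometrically onto $M\times\rho_c$, where $\rho_c$ is a ray in $Z$ starting at $y$. We denote the end of this ray by $c$ as well. Put
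\[ Y=\bigcup_{c\supset\sigma}\rho_c. \]
We call $M\times Y$ a \emph{core} and $Y$ a \emph{cross-section} of $\sigma$.

\begin{lemma}\label{core}
\begin{itemize}
\item[\rm(a)] The set $Y$ is closed and convex, and does not change if $x$ is replaced by another point of $M\times Y$. So every segment of $Y$ extends to a ray ending in a chamber $c\supset\sigma$.
\item[\rm(b)] Between any two cross-sections of $\sigma$ there is an isometry taking the end $c$ to the end $c$ for every $c\supset\sigma$.
\end{itemize}
\end{lemma}
\proof
Let $\xi$ be an interior point of $\sigma$, of type $v$, and let $\xi'$ be its antipode in $m$.

(a) Let $y'\in Z\setminus\{y\}$, $t>0$ and $z=(t\xi,y')$. Using $b_{\xi'}$ we see that $N_v(x,z)\geq t$. If $y'\in\rho_c$ and $t/\dd(y,y')$ exceeds a constant depending only on $v$, then $z\in x+c(V^+)$. In this case $N_v(x,z)=t$.

Conversely, suppose that $N_v(x,z)=t$, and write $z=x+s\eta$ with $\eta\in\Delta$. Then
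\[ t=-s\cos\angle_x(\eta,\xi')\leq-s\cos\dd_\Delta(\eta,\xi')\leq N_v(x,z)=t. \]
So $\angle_x(\eta,\xi')=\dd_\Delta(\eta,\xi')<\pi$. By (H1), the rays from $x$ to the points of the geodesic $\xi'\eta$ of $\Delta$ fill a flat sector. An initial arc of this geodesic lies in a chamber containing $\xi'$, and hence in some $h_c$. The ray from $z$ to $\xi'$ runs in the sector, so it eventually lies in $M\times\rho_c$. It also lies in $M\times\{y'\}$. Thus $y'\in\rho_c$.

Within any ball around $y$, the set $Y$ is therefore defined by $N_v(x,(t\xi,y'))\leq t$ for one large $t$. So $Y$ is closed and convex. Now let $Y'$ be the set constructed from a point $y'\in Y$. Then $Y'\subseteq Y$ by convexity. For large $t$, Lemma~\ref{finsler} applied in the half-flat $M\times\rho_c$ containing $(0,y')$ gives
\[ N_v((0,y'),(t\xi,y))=N_{-v}((t\xi,y),(0,y'))=t. \]
Hence $y\in Y'$, and $Y\subseteq Y'$.

(b) Let $M\times Y$ and $M'\times Y'$ be cores constructed at $x$ and $x'$. Identify $M$ and $M'$ with the hyperplane spanned by $\sigma$. The map $z\mapsto(z+k\xi)_k$ embeds both cores isometrically in the ultralimit of the pointed spaces $(X,x+k\xi)$. For large $k$, the translates by $k\xi$ of $(u,\rho_c(s))$ and $(u,\rho'_c(s))$ have the form $x+\eta$ and $x'+\eta$, for one vector $\eta$ over $c$. Their distance is thus at most $\dd(x,x')$. By (a) and (H4) the embedded cores are parallel. The resulting isometry takes flats parallel to $M$ to flats parallel to $M'$, and induces the required map $Y\to Y'$. \qed

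We may therefore write $Y_\sigma$ for the cross-section. If a line $\ell\subset Y_\sigma$ has ends $c,d$, then $M\times\ell$ is the image of a chart of $h_c\cup h_d$.

\subsection{Propagation of branching}

\begin{lemma}\label{somebranch}
If $X$ branches, then some $Y_\sigma$ branches.
\end{lemma}
\proof
Suppose that no cross-section branches. We show that two charts $f,f'$ that agree on $V^+$ are equal. Let $A,A'$ be their apartments and put $z=f(0)$. It suffices to pass from a sector $S$ on which they agree to an adjacent sector.

Let $c\subset A$ be the chamber of $S$. By Lemma~\ref{flats}(b), $c$ and the chamber of $A'$ corresponding to $-S$ span an apartment flat at $z$. Its chart agrees with $f'$ on $S\cup-S$, and hence everywhere. So we may assume that $c\subset A'$. Let $d\subset A$ and $d'\subset A'$ be the neighbours of $c$ along a panel $\sigma$. In the cross-section of $\sigma$ constructed from $A$ at $z$, both $\rho_c\cup\rho_d$ and $\rho_c\cup\rho_{d'}$ are lines, because both charts are isometric on the union of the two sectors. Hence $\rho_d=\rho_{d'}$, and the charts agree on the adjacent sector.

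If $X$ branched, there would be $x\neq x'$ and a vector $c(v)$ with $x+c(v)=x'+c(v)=z$. Choose apartments containing $c$ that are flat at $x$ and at $x'$. Their charts centred at $z$ agree on $V^+$ and differ at $-v$, a contradiction. \qed

The next lemma is the main step. Call two panels of a chamber \emph{linked} if the corresponding reflections do not commute.

\begin{lemma}\label{tree}
Let $\sigma,\tau$ be linked panels of a chamber $c$. If two distinct lines of $Y_\sigma$ share a ray ending in $c$, then $Y_\tau$ is an $\R$-tree.
\end{lemma}
\proof
By Lemma~\ref{core}(a) we may assume that the other ends of the two lines are chambers. Let $c$ correspond to $V^+$, and let $\alpha,\beta$ be the simple roots of $\sigma,\tau$. The lines give charts $f,f'$ that agree exactly on $\{\alpha\geq0\}$. Put $x=f(0)$.

Each chart determines a core of $\tau$ at $x$. Both cores contain the sectors $x+e(V^+)$ with $e\supset\tau$. So $\rho_e(t)\mapsto\rho'_e(t)$ is an isometry of their cross-sections, and we obtain isometric embeddings
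\[ j,j':\ker\beta\times Y\longrightarrow X,\qquad Y=Y_\tau. \]
Let $\Omega$ be the closed convex set on which they agree. Let $c_1$ be the neighbour of $c$ along $\tau$ in the common half-apartment $\{\alpha\geq0\}$. Let $\gamma=\rho_{c_1}\cup\rho_c$, parametrized towards $c$. On $\ker\beta\times\gamma=V$, the maps $j,j'$ are $f,f'$.

Put $L=\ker\alpha\cap\ker\beta$, and let $\nu\in\ker\beta$ be the unit vector orthogonal to $L$ with $\alpha(\nu)>0$. Then $\alpha=\sin\vartheta\,\nu-\cos\vartheta\,\beta$, where $0<\vartheta<\pi/2$ because the panels are linked. Put $\kappa=\cot\vartheta>0$. The set $\Omega$ is invariant under translation by $L$ and by positive multiples of $\nu$. Hence
\[ \Omega=\{(l+s\nu,y):l\in L,\ s\geq g(y)\} \]
for a convex function $g:Y\to[-\infty,\infty]$ with $g(\gamma(t))=\kappa t$. We establish three properties of $g$.

\emph{(1) The function $g$ is finite and $\kappa$-Lipschitz.} Modulo $L$, the vertex of $c$ outside $\tau$ is a positive multiple of $\kappa\nu+\beta$. If $j$ and $j'$ agree at a point, they agree along the ray from that point to the corresponding vertex of any $e\supset\tau$. By Lemma~\ref{core}(a), this gives $g(y')\leq g(y)+\kappa\,\dd(y,y')$ for all $y,y'$.

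\emph{(2) Along every ray $\rho$ ending in $c_1$, the slope of $g$ is $-\kappa$.} By (1), the convex function $g(\rho(t))+\kappa t$ is non-decreasing. Comparison with $\gamma$ shows that it is bounded. So it is constant.

\emph{(3) The directional derivatives of $g$ take only finitely many values.} Let $\lambda$ be the initial slope of $g$ along the ray $\rho$ from $y$ to a chamber $e$. Put $z=j(g(y)\nu,y)$. Centred at $z$, the restrictions of $j,j'$ to $\ker\beta\times\rho$ are the maps $\eta\mapsto z+\eta$ on the cones over two half-apartments. They agree at $l+s\nu+t\beta$ exactly when $s\geq g(\rho(t))-g(y)$. Suppose that $\{s=\lambda t\}$ is not a reflection hyperplane. Then some open sector in $\{t>0\}$ meets both of its sides. The maps agree at small vectors on a ray of this sector with $s>\lambda t$. By Lemma~\ref{flats}(c) they agree at all small vectors of the sector, including some with $s<\lambda t$. This contradicts the convexity of $g$, and (3) follows.

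At a point $y$, the derivative of $g$ extends continuously to the completed space of directions. By (3) it is constant along arcs. Suppose that a direction makes an angle $\varphi\in(0,\pi)$ with the direction to $c_1$. The two directions are joined by an arc, so both have derivative $-\kappa$. Take the midpoint of the points at distance $t$ in these directions. Its value under $g$ is at most $g(y)-\kappa t+o(t)$, while its distance from $y$ is at most $t\cos(\varphi/2)$. This contradicts (1).

Thus every direction makes an angle $0$ or $\pi$ with the direction to $c_1$. By (H2), the slope of $b_{c_1}$ on any segment of $Y$ is first $-1$ and then $1$, where either part may be empty. So the rays from the endpoints to $c_1$ merge, and their union contains the segment. All triangles in $Y$ are therefore tripods. \qed

\begin{prop}\label{alltrees}
If a $\Delta$-space branches and none of its cross-sections is a line, then all its cross-sections are $\R$-trees.
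\end{prop}
\proof
By Lemmas~\ref{core}(a), \ref{somebranch} and~\ref{tree}, some $Y_\tau$ is a tree. It is geodesically complete and not a line, so it has a branch point. Hence for every $e\supset\tau$ it contains two distinct lines sharing a ray to $e$. Apply Lemma~\ref{tree} to the panels of $e$ linked with $\tau$, and repeat. Since the diagram and the chamber graph are connected, we reach every panel. \qed

\subsection{Verification of the axioms}\label{axioms}

Now let $\Delta=\partial X$, and suppose that $X$ branches. By thickness each $Y_\sigma$ has at least three ends, so it is a tree by Proposition~\ref{alltrees}. We use the types and charts defined above.

Axioms (EB1) and (EB3) follow from Lemma~\ref{flats}(a) and (b). A transition map is a type-preserving isometry between convex subsets of $V$. Its linear part agrees at each vector of its domain with some element of $W$. A real vector space is not a finite union of proper subspaces, so one element of $W$ works for all vectors. This is (EB4).

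For (EB2), we show that the germs at $x$ of any two sectors $x+c(V^+)$ and $x+d(V^+)$ lie in the image of one chart. Argue by induction along a gallery from $c$ to $d$. Suppose that the claim holds for $d$, and let $d'$ be adjacent to $d$ along $\sigma$. By Lemma~\ref{flats}(c) we may assume that the apartment of the chart contains $d$. In the resulting core $M\times Y_\sigma$, the germs of $c$ and $d'$ each lie in the product of $M$ with the germ of a ray at the base point. In a tree, two such germs lie on one line. By Lemma~\ref{core}(a) this line can be chosen to have chambers as ends. It gives the required chart, and the first main result is proved.

\section{Proof of the second main result}

From now on $\Delta=\partial X$ and $X$ does not branch. The ends of $Y_\sigma$ are then exactly the chambers containing $\sigma$. They are the poles of the half-apartments $h_c$, so any two of them are at Tits distance $\pi$.

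\subsection{Geodesic symmetries}

Let $s_x:X\to X$ reverse all lines through $x$, and let $\iota_x\xi$ be the unique point $x$-opposite $\xi$. On each apartment flat at $x$, the involution $\iota_x$ is the antipodal map. Hence it is an automorphism of $\Delta$, not necessarily type-preserving. In the same way, a point $y$ of a cross-section defines an involution $j_y$ of its ends.

\begin{lemma}\label{parallelogram}
Let $F$ be the image of a chart, identified with $V$. For $v\in V$, the automorphism $\iota_{x+v}\iota_x$ does not depend on $x\in F$. Consequently $\iota_{s_xz}=\iota_x\iota_z\iota_x$ for all $x,z\in X$.
\end{lemma}
\proof
Let $\sigma$ be a panel of $A=\partial F$, with root $\alpha$. Write $F=M\times\ell$ inside the core of $\sigma$, and abbreviate $j_{\ell(t)}$ to $j_t$. For $x\in F$, the map $\iota_x$ sends $h_c$ to $h_d$, where $d=j_{\alpha(x)}c$. So $\iota_{x+v}\iota_x$ fixes $A$ pointwise and acts on the chambers containing $\sigma$ as
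\begin{equation}\label{onpanel}
j_{\alpha(x+v)}\,j_{\alpha(x)}.
\end{equation}

Choose the fundamental chamber so that neither $\alpha$ nor $-\alpha$ is simple. Let $\omega_1,\dots,\omega_r$ be the basis dual to the simple roots. There are $i\neq k$ with $\alpha(\omega_i)\neq0\neq\alpha(\omega_k)$. For $v\in\R\omega_i$ and $v'\in\R\omega_k$, compare
\[ \iota_{x+v}\iota_x\qquad\mbox{and}\qquad\iota_{x+v+v'}\iota_{x+v'}. \]
By (\ref{onpanel}), they act in the same way at the $i$th panel of the fundamental chamber, and trivially at its other panels. They are equal by Lemma~\ref{rigid}. Reading this equality at $\sigma$ gives $j_{a+s}j_a=j_{a+s+t}j_{a+t}$ for all real $a,s,t$.

Thus (\ref{onpanel}) is independent of $x$, for every $v\in V$ and every panel of $A$. Lemma~\ref{rigid} gives the first assertion. For the second, choose $F$ through $x$ and $z$, and take $v=x-z$. \qed

\begin{lemma}\label{symmetric}
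The map $x\mapsto\iota_x$ is injective, and each $s_x$ is an isometry.
\end{lemma}
\proof
Given $z_0,z_1$, define $z_k$ for $k\in\mathbb{Z}$ by $z_{k+1}=s_{z_k}z_{k-1}$. These points are equally spaced on a line. Suppose that $z_0\neq z_1$ and $\iota_{z_0}=\iota_{z_1}$. By Lemma~\ref{parallelogram} all $\iota_{z_k}$ are equal. For any $\xi$, all $z_k$ then lie on lines with ends $\xi$ and $\iota_{z_0}\xi$. So $b_\xi$ is affine on the line through the $z_k$. The ends $\eta^\pm$ of that line therefore satisfy $\angle(\xi,\eta^+)+\angle(\xi,\eta^-)=\pi$ for every $\xi$. Then $\eta^+$ has only one antipode, contrary to thickness.

Injectivity and Lemma~\ref{parallelogram} give $s_xs_zs_x=s_{s_xz}$. So for any $z_0,z_1$, the points $s_xz_k$ are again equally spaced on a line. Divide $\dd(x,s_xz_k)=\dd(x,z_k)$ by $k$ and let $k\to\infty$. We obtain $\dd(s_xz_0,s_xz_1)=\dd(z_0,z_1)$. \qed

An isometry $g$ satisfies $\iota_{gx}=g\iota_xg^{-1}$, so it is determined by its action on $\Delta$. In particular the \emph{transvection} $a_v=s_{x+v/2}s_x$, which translates $F$ by $v$, does not depend on $x\in F$. A core is preserved by the symmetries at its points. Hence every cross-section is homogeneous.

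\subsection{The ultrapower}

Let $X^*$ and $\Delta^*$ be the metric ultrapowers of $X$ and $\Delta$. Then $\Delta^*$ is a thick building of type $W$, whose chamber set is the ultrapower of that of $\Delta$. Limits of rays define a $1$-Lipschitz map $\Delta^*\to\partial X^*$, and make $X^*$ a $\Delta^*$-space. Each panel of $\Delta^*$ has a core that is an ultralimit of cores of $X$.

\begin{lemma}\label{ultra}
The space $X^*$ does not branch. Any two distinct parallel lines in a cross-section of $X^*$ lie in a flat plane of that cross-section.
\end{lemma}
\proof
A cross-section of $X$ is homogeneous, geodesically complete and not a line. So each of its points $y$ lies on a line $\ell$ and is the projection to $\ell$ of a point at distance $1$ from $\ell$. This passes to ultralimits, so no cross-section of $X^*$ is a line. If $X^*$ branched, all its cross-sections would be trees by Proposition~\ref{alltrees}. Then each $Y_\sigma$, being a convex subset of its ultrapower, would be a tree with at least three ends. But $X$ does not branch.

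The geodesic symmetries of $X^*$ are thus well defined. They are limits of symmetries of $X$, and hence isometries. The parallel set of a line is invariant under the symmetries at its points, so it is geodesically complete. A flat strip therefore extends to a flat plane. By uniqueness of extensions, this plane lies in every geodesically complete convex subset containing the strip. \qed

In particular, $\Delta^*\to\partial X^*$ is onto. By Lemma~\ref{flats}(a), each point of $\partial X^*$ has a well-defined type, and the ends of a line have opposite types.

\begin{prop}\label{nostrip}
A line $\ell$ in a cross-section $Y_\sigma$ of $X$ is parallel to no other line of the ultrapower $Y_\sigma^*$.
\end{prop}
\proof
Otherwise $\ell$ lies in a flat plane $\Pi\subseteq Y^*_\sigma$. Put $F=M\times\ell$ and $A=\partial F$. Choose an origin $x\in F$, and a unit vector $w$ of $\Pi$ orthogonal to $\ell$. Let $c$ be an end of $\ell$ and $\tau$ a panel of $c$ linked with $\sigma$. Let $\alpha,\beta$ be the roots of $\sigma,\tau$ that are positive on $c$. Let $p,q$ be the vertices of $c$ outside $\sigma$ and $\tau$ respectively, so that $\beta(p)=\alpha(q)=0$. Every ray of $\Pi$ ends in a chamber. Hence
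\begin{equation}\label{types}
u+u'\mbox{ has the type of }u+|u'|\alpha\qquad(u\in M,\ u'\in\Pi).
\end{equation}

\emph{Step 1: the core of $\tau$ and the line $\R w$ span a product.} The apartment $A$ is flat at each point $x_s=x+sw$. Let $P_s\subseteq X^*$ be the core of $\tau$ constructed from $A$ at $x_s$. Its Hausdorff distance from $P_0$ is at most $|s|$, so the two cores are parallel. We claim that the projection $x'$ of $x_s$ to $P_0$ is $x$.

Suppose not; we may assume that $s>0$. The projection of $F+sw$ is a flat in $P_0$ through $x'$, parallel to $F$. Each $b_\eta$ with $\eta\in A$ takes the same value at $x$, $x_s$ and $x'$. So the direction $w'$ from $x$ to $x'$ is orthogonal to $F$. By Lemma~\ref{ultra}, $\beta$ and $w'$ span a flat plane in $Y_\tau^*$. Since $\dd(x_s,x')<\dd(x_s,x)$, the angle $\psi$ between $w$ and $w'$ at $x$ is less than $\pi/2$. By (\ref{types}) and its analogue for $\tau$, the vectors
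\begin{align*}
p_\varphi&=p+\alpha(p)\bigl((\cos\varphi-1)\alpha+\sin\varphi\,w\bigr),\\
q_\varphi&=q+\beta(q)\bigl((\cos\varphi-1)\beta+\sin\varphi\,w'\bigr)
\end{align*}
have the types of $p$ and $q$. Computing in the parallel set of $F$ gives
\[ \<p_\varphi,q_\varphi\>_x=\<p,q\>+\alpha(p)\beta(q)\bigl((1-\cos\varphi)^2\<\alpha,\beta\>+\sin^2\varphi\cos\psi\bigr). \]
For small $\varphi>0$ this exceeds $\<p,q\>=[p,q]$, contrary to Lemma~\ref{flats}(a). The claim follows.

Thus $\dd(z,x_s)^2=\dd(z,x)^2+s^2$ for all $z\in P_0$ and $s\in\R$. Both Busemann functions of the line $x+\R w$, normalized at $x$, therefore vanish on $P_0$. By (H3), $X^*$ contains a convex product $P_0\times\R w$. In particular it contains $\ker\beta\times Y_\tau\times\R w$, where $Y_\tau$ is the cross-section in $X$.

\emph{Step 2: this product violates Lemma~\ref{finsler}.} Let $u$ be a positive multiple of $q$, small enough that $[u+\alpha,\alpha]=1$. Write $u=u_0+\beta(u)\beta$ with $u_0\in\ker\beta$. Then
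\[ \alpha(u_0)=-\beta(u)\<\alpha,\beta\>\neq0. \]
For a line $\gamma$ of $Y_\tau$ running from an end $d$ to $c$, consider the line
\[ t\longmapsto\bigl(tu_0,\ \gamma(\beta(u)t),\ tw\bigr). \]
Its forward direction is that of $u+w$, which has type $u+\alpha$ by (\ref{types}). So its backward velocity $\zeta_d$ has type $-u-\alpha$. Since $-\alpha\in W\alpha$, we get $N_\alpha(x,x+t\zeta_d)=t$ for $t>0$.

At least two ends $d,d'$ occur in this way. Otherwise $Y_\tau$ would be a union of parallel lines, which is impossible since it has three ends at mutual distance $\pi$. As $\angle(d,d')=\pi$, the midpoint of $x+t\zeta_d$ and $x+t\zeta_{d'}$ lies within $o(t)$ of the point $x-t(u_0+w)$ of $M\times\Pi$. Lemma~\ref{finsler} gives
\[ N_\alpha(x,x-t(u_0+w))\leq t+o(t). \]
By (\ref{types}), the left-hand side is at least $t\sqrt{1+\alpha(u_0)^2}$. This is a contradiction. \qed

\subsection{Root elations}

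Fix a core $M\times Y$ of a panel $\sigma$, a chamber $c\supset\sigma$, and the half-apartment $h=h_c$, with root $\alpha$. Call a line of $Y$ \emph{vertical} if it ends in $c$, and parametrize vertical lines by the \emph{height} $-b_c$. For two of them, $\dd(\ell(t),\ell'(t))$ is convex and non-increasing in $t$.

\begin{lemma}\label{limits}
Let $\ell$ be vertical, and let $u_k$ be isometries inducing root elations of $h$. If they converge pointwise on $M\times\ell$, then they converge pointwise on $X$ to a bijective isometry inducing a root elation of $h$.
\end{lemma}
\proof
The set on which the $u_k$ converge is closed and convex. It contains $M\times\ell$, and also the rays from $M\times\ell$ to all points fixed by $U_h$. By Lemma~\ref{rigid} its boundary is $\Delta$, so it equals $X$. The limit $u$ is an isometric embedding that fixes those same boundary points. Its image is closed, convex and geodesically complete. The boundary of the image thus contains a chamber $e\subset h$ with all its neighbours, and the opposite chamber $\iota_{ux}e$. Lemma~\ref{rigid} shows that $u$ is onto. \qed

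\begin{lemma}\label{elation}
For vertical lines $\ell,\ell'$ there is an isometry of $X$ that induces a root elation of $h$ and maps $(v,\ell(t))$ to $(v,\ell'(t))$ for all $v\in M$ and $t\in\R$.
\end{lemma}
\proof
Let $a_t$ and $a'_t$ be the transvections by $t\alpha$ along $M\times\ell$ and $M\times\ell'$. The lines $t\mapsto a_{-k}\ell'(t+k)$ have an ultralimit that is parallel to $\ell$ and parametrized by height. By Proposition~\ref{nostrip} it is $\ell$. So $\dd(\ell(t),\ell'(t))\to0$ as $t\to\infty$. It follows that $u_k=a'_{-k}a_k$ converges on $M\times\ell$ to the stated map.

Let $\tau$ be a panel of $h$ outside its boundary, with root $\beta$. The two chambers of $h$ containing $\tau$ are joined by a line of $Y_\tau$, which is unique by Proposition~\ref{nostrip}. By (\ref{onpanel}) and Lemma~\ref{core}(b), both $a_k$ and $a'_k$ act on the chambers containing $\tau$ as the transvection by $k\beta(\alpha)$ along this line. Hence $u_k$ induces a root elation of $h$. Apply Lemma~\ref{limits}. \qed

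These isometries preserve the core by Lemma~\ref{core}(a), and they preserve heights.

\begin{lemma}\label{contract}
For all $R,\epsilon>0$ there is an integer $L>0$ such that, for all vertical $\ell,\ell'$ and all $t$,
\[ \dd(\ell(t),\ell'(t))\leq R\quad\Longrightarrow\quad\dd(\ell(t+L),\ell'(t+L))\leq\epsilon. \]
\end{lemma}
\proof
Suppose that there is a counterexample for each $L$. Using Lemma~\ref{elation} and transvections, we may assume that $\ell$ is fixed and $t=-L$. The ultralimit of the lines $\ell'$ is then parallel to $\ell$ and different from it. This contradicts Proposition~\ref{nostrip}. \qed

\subsection{Filling all apartments}

\begin{lemma}\label{visible}
Any two ends of a cross-section are joined by a line.
\end{lemma}
\proof
Let $\rho$ be a ray to an end $d\neq c$. Since $\angle(c,d)=\pi$, we may assume by (H2) that the height decreases along $\rho$ at rate at least $1/2$. For integers $i\geq0$, let $t_i$ be the height of $\rho(i)$ and $\ell_i$ the vertical line through $\rho(i)$. Then $\dd(\ell_i(t),\ell_{i+1}(t))\leq2$ for $t\geq t_i$.

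Let $n_t(\ell,\ell')$ be the least number of steps in a chain of vertical lines from $\ell$ to $\ell'$ whose consecutive members are within distance $2$ at height $t$. It is non-increasing in $t$. Take $L$ from Lemma~\ref{contract} for $R=4$ and $\epsilon=2$. Omitting every other line of a chain gives $n_{t+L}\leq\lceil n_t/2\rceil$.

We claim that $n_{t_i}(\ell_i,\ell_k)\leq4L$ for all $k\geq i$. This is clear if $k-i\leq2L$. Otherwise, since $t_i\geq t_{i+2L}+L$, induction on $k-i$ gives
\[ n_{t_i}(\ell_i,\ell_k)\leq2L+n_{t_i}(\ell_{i+2L},\ell_k)\leq2L+2L. \]
Thus $\dd(\rho(i),\ell_k(t_i))\leq8L$ for all $k\geq i$. As $t_i\to-\infty$, Lemma~\ref{contract} shows that $(\ell_k(t))_k$ is a Cauchy sequence for each $t$. The limit is a vertical line passing within $8L$ of every $\rho(i)$. Its other end is $d$. \qed

By this lemma, an apartment bounds a flat as soon as it shares a half-apartment with one that does. Hence every apartment bounds a flat $F$. The parallel set $F\times Z$ is invariant under the symmetries at its points, so it is geodesically complete. Since $\Delta$ contains no round sphere of dimension $r$, the factor $Z$ is a point. So $F$ is unique.

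Lemmas~\ref{elation} and~\ref{visible} show that the root elations of $h$ induced by isometries are transitive on the apartments containing $h$. Since $U_h$ acts freely on these apartments, they make up all of $U_h$. This proves the second main result.

\section{Proof of the third main result}

Let $G$ be the group generated by the root groups. It acts isometrically on $X$, and transitively on the pairs of opposite chambers of $\Delta$. Fix an apartment $A$ and its flat $F$. The pointwise stabilizer $T$ of $A$ in $G$ acts on $F$ by translations. This defines a homomorphism $\lambda:T\to V$.

\subsection{An absolute value}

Let $h\subset A$ be a half-apartment with root $\alpha$, and write $F=M\times\ell$ as before. For $1\neq u\in U_h$, the function $\dd(u\ell(t),\ell(t))$ is convex, unbounded, and tends to $0$ as $t\to\infty$. So it takes the value $1$ at a unique $t$. Put $\|u\|=e^t$, and put $\|1\|=0$.

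\begin{lemma}\label{norm}
\begin{itemize}
\item[\rm(a)] We have $\|u^{-1}\|=\|u\|$ and $\|uu'\|\leq B\max(\|u\|,\|u'\|)$ for a constant $B$.
\item[\rm(b)] For $a\in T$ we have $\|aua^{-1}\|=e^{\alpha(\lambda(a))}\|u\|$.
\item[\rm(c)] If $\|u_i^{-1}u_k\|\to0$ as $i,k\to\infty$, then $u_k$ converges pointwise on $X$ to some $u\in U_h$, and $\|u^{-1}u_k\|\to0$.
\item[\rm(d)] For $u\neq1$ the numbers $\|u^k\|$ are unbounded. In particular $U_h$ is torsion-free.
\end{itemize}
\end{lemma}
\proof
Part (b) follows from the definition, (a) from Lemma~\ref{contract}, and (c) from Lemmas~\ref{contract} and~\ref{limits}. If $\|u^k\|$ is bounded, then $u$ has a bounded orbit and fixes a point $z$. It also fixes some chamber $e\subset h$ with all its neighbours, and hence the opposite chamber $\iota_ze$. So $u=1$ by Lemma~\ref{rigid}. \qed

Call a subgroup of $U_h$ \emph{closed} if it is closed under pointwise limits on $X$. Centralizers in $U_h$ of sets of isometries are closed.

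\begin{lemma}\label{ostrowski}
Let $Q\neq0$ be an abelian subgroup of $U_h$, written additively, that is a vector space over a field $k$. Suppose that for each $t\in k^\times$ some element of $T$ acts on $Q$ as multiplication by $t^2$. Then $k$ is a dense subfield of a field $\widehat k\in\{\R,\C\}$, in such a way that for a positive power $|\cdot|$ of the usual absolute value and a constant $B'$,
\begin{equation}\label{estimate}
\|t^2v\|=|t|^2\|v\|,\qquad\|tv\|\leq B'|t|\,\|v\|\qquad(t\in k,\ v\in Q).
\end{equation}
If $Q$ is closed, the action of $k$ extends to a faithful action of $\widehat k$. This action commutes with each element of $T$ that acts $k$-linearly on $Q$.
\end{lemma}
\proof
The field has characteristic $0$ by Lemma~\ref{norm}(d). By Lemma~\ref{norm}(b), the first equation in (\ref{estimate}) defines a multiplicative function $|\cdot|$ on $k$. Write $\lesssim$ for inequality up to a constant factor, and let $|t|\leq1$. Apply Lemma~\ref{norm}(a) to
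\[ (1-t^2)^2v=v-2t^2v+t^4v,\qquad(1+t)^2v=2v+2t^2v-(1-t)^2v. \]
We get $|1+t||1-t|\lesssim1$ and $|1+t|\lesssim\max(1,|1-t|)$. Together these give $|1+t|\lesssim1$. Hence a positive power of $|\cdot|$ satisfies the triangle inequality \cite[Chapter~2]{Cas}. Every positive integer is a sum of four squares, so Lemma~\ref{norm}(a),(d) shows that $|\cdot|$ is unbounded on $\mathbb{Z}$. Ostrowski's theorem \cite[Chapter~3]{Cas} gives the embedding in $\widehat k$.

For $t\neq0$, choose $s\in\mathbb{Q}$ with $|t|\leq|s|^2\leq2|t|$. The identity
\[ t=\Bigl(s+\frac{t}{4s}\Bigr)^2-\Bigl(s-\frac{t}{4s}\Bigr)^2 \]
gives the inequality in (\ref{estimate}). If $Q$ is closed and $t_i\in k$ tends to $z\in\widehat k$, then Lemma~\ref{norm}(c) lets us define $zv=\lim t_iv$. By (\ref{estimate}) this is a ring action. It is faithful because $\widehat k$ is a field, and commutation relations pass to the limit. \qed

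\subsection{The building at infinity}

We use the classification of Moufang buildings by Tits \cite{Tits74} and Tits--Weiss \cite[Chapters 17, 40, 41]{TW}. It implies that a thick irreducible Moufang spherical building of rank $r\geq2$ with torsion-free root groups is the building of one of the following:
\begin{itemize}
\item[(i)] an absolutely simple algebraic group over a field $k$ of characteristic $0$;
\item[(ii)] a projective space over a skew field $D$ of characteristic $0$;
\item[(iii)] a non-degenerate hermitian or skew-hermitian form of Witt index $r$ on a vector space $E$ over such a skew field $D$. The involution may be trivial, and $E$ may be infinite-dimensional.
\end{itemize}

\begin{prop}\label{real}
The building $\Delta$ is that of a simple real Lie group, or that of the form on $\K^r\oplus H$ for an infinite-dimensional inner product space $H$. In both cases some root group contains a non-zero real root space $Q$ of finite dimension, normalized by $T$, on which $\|\cdot\|$ is bounded on bounded sets and continuous at $0$.
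\end{prop}
\proof
\emph{Case (i).} Let $\mathbf{G}$ be the adjoint group, with Lie algebra $\mathfrak{g}$. Let $\mathbf{L}\mathbf{N}$ be the Levi decomposition, determined by $A$, of a minimal parabolic $k$-subgroup; see \cite{BT}. The adjoint representation is absolutely irreducible. So $\mathfrak{g}^{\mathbf{N}}$ is an absolutely irreducible $\mathbf{L}$-module, and it is the root space of the highest relative root. The exponential map identifies it with the centre $Q$ of $\mathbf{N}(k)$, which is a closed subgroup of a root group. The diagonal matrices of a corresponding $\mathrm{SL}_2(k)$ give elements of $T$ that act on $Q$ by the squares. Thus Lemma~\ref{ostrowski} applies.

The group $G$ is Zariski dense in $\mathbf{G}$ and meets the big cell in $\mathbf{N}^-(k)\,T\,\mathbf{N}(k)$. Hence $T$ is Zariski dense in $\mathbf{L}$. By Schur's lemma, $\widehat k$ acts on $Q$ by scalars from $k$. Therefore $k=\widehat k$ is $\R$ or $\C$.

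\emph{Cases (ii) and (iii).} Here some root group is $(D,+)$. For each $t\in D^\times$, the matrix $\mathrm{diag}(t,t^{-1})$ gives an element of $T$ acting by $b\mapsto tbt$. Apply Lemma~\ref{ostrowski} to $Q=D$ and the centre $k$ of $D$. Let $z\in\widehat k$, denote its action by $z*b$, and put $e=z*1$. Then $z*t^2=tet$. Replacing $t$ by $t+1$ gives $2(z*t)=te+et$. Hence $t^2e+et^2=2tet$ for all $t\in D$.

In other words, each $t$ commutes with $\delta(t)=te-et$. Replacing $t$ by $t+e$ shows that $\delta^2=0$. Then $0=\delta^2(t^2)=2\delta(t)^2$, so $e$ is central and $z$ acts as the scalar $e$. Thus $k=\widehat k$.

For any $t\in D$, apply Lemma~\ref{ostrowski} to the field $k(t)$ acting on itself. The resulting absolute value extends that of $k$. So $k(t)$ embeds continuously in $\C$, and $t$ is algebraic over $\R\subseteq k$. By Frobenius' theorem, $D$ is $\R$, $\C$ or $\HH$. We are back in case (i), unless we are in case (iii) with $E$ infinite-dimensional.

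In that situation, if $D=\R$ or $\HH$, the involution is $\R$-linear. After scaling the form it is the standard one, and we keep $Q=D$. If $D=\C$, the involution is non-trivial, because a non-degenerate complex symmetric or alternating form of finite Witt index has finite dimension. Let $k_0$ be its fixed field. The unitary transvections with a given isotropic centre form the centre $Q\cong k_0$ of a root group, and Lemma~\ref{ostrowski} applies through $\mathrm{SL}_2(k_0)$. Since $Q$ is closed and one-dimensional, $k_0=\widehat{k_0}$. As $k_0$ has a quadratic extension, it is $\R$. So $D=k_0(i)$ again carries the standard involution.

An anisotropic alternating form is zero-dimensional, and an anisotropic skew-hermitian form over $\HH$ has dimension at most one. So, up to a scalar, our form is hermitian and has definite anisotropic part. Thus $E=\K^r\oplus H$. In every case the assertion about $Q$ follows from (\ref{estimate}) and Lemma~\ref{norm}(a), by expanding vectors in a real basis. \qed

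\subsection{The isometry}

Let $X_0$ be the symmetric space of the Lie group, or the space $X_r(H)$, which is not yet known to be complete. The group $G$ acts transitively on $X_0$. In the first case it is a connected simple Lie group. In the second it is the directed union of the connected special isometry groups of the finite-dimensional subspaces of $E$ that contain the span $E_0$ of the vertices of $A$.

Let $F_0\subset X_0$ be the flat of $A$, with translation homomorphism $\lambda_0:T\to V$. Choose $o\in F_0$, with stabilizer $K$, and a chamber $c\subset A$. Let $U$ be generated by the groups $U_h$ with $c\subset h\subset A$. In both cases $\lambda_0$ is onto, $K$ is transitive on chambers, and we have the Iwasawa decomposition $G=UTK$.

\begin{lemma}
After rescaling $X_0$, we have $\lambda=\lambda_0$.
\end{lemma}
\proof
Let $\alpha$ be the root belonging to $Q$, and let $a\in T$ satisfy $\alpha(\lambda_0(a))<0$. Conjugation by the powers of $a$ contracts $Q$ to $0$. Proposition~\ref{real} and Lemma~\ref{norm}(b) give $\alpha(\lambda(a))<0$. It follows that the homomorphisms $\alpha\circ\lambda$ and $\alpha\circ\lambda_0$ are positively proportional. Conjugating by the stabilizer of $A$, we get the same relation for every root in $W\alpha$. These roots span $V$. \qed

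\begin{lemma}
The group $K$ fixes a point of $X$.
\end{lemma}
\proof
It suffices to show that $K$ has bounded orbits. Suppose first that $G$ is a Lie group. A bounded subset of $Q$ moves each point of $X$ a bounded distance. The Lie algebras of finitely many conjugates of $Q$ span that of $G$. So a finite product of conjugates of bounded subsets of $Q$ contains a neighbourhood of the identity. The compact group $K$ is covered by finitely many translates of this neighbourhood, and hence has bounded orbits.

In the infinite-dimensional case, choose a subspace $E_1\supset E_0$ of dimension $4r+1$, and let $G_1\leq G$ be its connected special isometry group. It contains $Q$. So $K_1=K\cap G_1$ has bounded orbits by the same argument. Let $T_0\leq T$ be the group of elements of $G$ fixing $E_0$ pointwise. It lies in $\ker\lambda_0=\ker\lambda$, so it fixes both $F_0$ and $F$ pointwise. By Witt's theorem, for $g\in K$ there is $a\in T_0$ with $agE_0\subset E_1$, and then an element of $K_1$ agreeing with $ag$ on $E_0$. (The spare dimensions allow us to adjust determinants.) Thus $K=T_0K_1T_0$, and the $K$-orbit of a point of $F$ is bounded. \qed

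Let $x\in X$ be fixed by $K$. We show that $x\in F$. Choose an interior point $\xi$ of $c$ that has the same type as its antipode $\xi'\in A$. For each $\eta\in\Delta$ of this type, normalize the Busemann functions $b_\eta$ on $X$ and $b^0_\eta$ on $X_0$ to vanish at $x$ and $o$. Then
\begin{equation}\label{busemann}
b_\eta(gx)=b^0_\eta(go)\qquad(g\in G).
\end{equation}
Indeed, by $K$-invariance we may take $\eta=\xi$. The proof of Lemma~\ref{elation} shows that each generator of $U$ moves a ray of $F$ towards $\xi$ by a distance tending to $0$. So $U$ preserves $b_\xi$, as it preserves $b_\xi^0$. For $g\in UaK$ with $a\in T$, both sides of (\ref{busemann}) are therefore $-\<\lambda(a),\xi\>$.

Now put $\eta'=\iota_x\xi$, and choose $g\in G$ mapping $(\xi,\xi')$ to $(\xi,\eta')$. The function $(b_\xi+b_{\eta'})\circ g-(b_\xi+b_{\xi'})$ is constant. By (\ref{busemann}) its value is
\[ (b^0_\xi+b^0_{\eta'})(go)=\min_{X_0}(b^0_\xi+b^0_{\eta'})\leq0. \]
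Since $\xi$ and $\eta'$ are $x$-opposite, $b_\xi+b_{\eta'}\geq0$. Hence $b_\xi+b_{\xi'}\geq0$, with equality at $x$. By (H3), $\xi$ and $\xi'$ are $x$-opposite. So $A$ is flat at $x$, and $x\in F$.

The $G$-equivariant map $X_0\to X$ given by $go\mapsto gx$ is well defined. It takes $F_0=To$ isometrically onto $F$. Any two points of $X_0$ lie in a translate of $F_0$, and every point of $X$ lies in a translate of $F$. So this map is a surjective isometry. In particular $X_0$ is complete, and in the infinite-dimensional case $H$ is a Hilbert space. This proves the third main result.

\section{Proof of the applications}

\emph{Theorem~\ref{polygons}.} If $X$ does not branch, the third main result gives (ii). Otherwise $X$ is an $\R$-building, and $u_o$ is a valuation with the stated weights by the main result of \cite{SV1}. Suppose that $u_o$ is trivial. In each cross-section constructed at $o$, which is a tree, the rays $\rho_c$ then meet only in their origin. So an apartment is flat at $o$ as soon as it shares a half-apartment with one that is. Hence all apartments are flat at $o$, and $\eta\mapsto o+\eta$ is an isometry $C\Gamma\to X$. \qed

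\emph{Theorem~\ref{products}.} As a metric space, a spherical building is the join of a possibly empty round sphere and finitely many thick irreducible buildings \cite[3.3, 3.7]{KL}. For a geodesically complete Hadamard space, every join decomposition of the Tits boundary comes from a product decomposition \cite[II.9.24]{BH}. The sphere corresponds to a Euclidean factor, and the buildings of rank one are discrete. The main results apply to the remaining factors. \qed

\section{Some examples}

Every thick spherical building is the Tits boundary of its own cone, which is an $\R$-building. So the first main result places no restriction on $\Delta$, and the Tits boundary alone does not decide between the two cases. Examples of the branching case beyond the locally compact setting include the asymptotic cones of irreducible symmetric spaces of higher rank \cite{KL}. The spaces $X_r(H)$ show that the non-branching case also gains new members.

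The hypotheses on rank and on geodesics are needed. In rank one, every Hadamard manifold of curvature at most $-1$ has a discrete Tits boundary. Without geodesic completeness, one may multiply $X$ by any bounded Hadamard space and keep the same boundary.

\end{document}
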